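\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{{\rm dist}\,}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]

\title{Turning good directions and instant fattening for the mean curvature flow of rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For each $m\ge3$ a bounded domain $\Omega\subset\R^m$ of class $C^0$ is constructed whose boundary fattens instantly under motion by mean curvature. Thus a closed hypersurface that is locally the graph of a continuous function need not determine its evolution on any interval of time. This cannot happen for closed curves in the plane, nor for a single uniformly continuous graph. In particular, the evolutions of smooth inner and outer approximations of $\Omega$ do not approach each other. It is first shown that the flow rapidly replaces a fine laminate of two sets by the set where the sum of their signed distance functions is positive. This operation is then iterated so as to carry an arbitrarily small perturbation around a closed polygon. The perturbation is amplified whenever the good direction, in which the boundary is a graph, turns.
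\end{abstract}

\section{Introduction}

This paper concerns the motion by mean curvature of the boundary of a bounded domain $\Omega\subset\R^m$ of class $C^0$. We show that for every $m\ge3$ this motion can be non-unique from the first instant. The non-uniqueness is not caused by the shape of the boundary near any one point. It comes from the way in which the directions of the local graphs turn along the boundary.

A connected open set $\Omega$ is {\it of class $C^0$} if near each boundary point it is, in suitable orthonormal coordinates, the region above the graph of a continuous function. Following Ball \& Zarnescu \cite{BZ}, we call the upward unit vector of such a coordinate system a {\it good direction}. The evolution of $\partial\Omega$ is defined by the level set method of Evans \& Spruck \cite{ES} and Chen, Giga \& Goto \cite{CGG}. Let $v_0$ be continuous, constant outside a compact set, and have zero set $\partial\Omega$. There is a unique bounded uniformly continuous viscosity solution of
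\begin{equation}\label{lse}
v_t=\M v:=\Delta v-\frac{D^2v(Dv,Dv)}{|Dv|^2},\qquad v(\cdot,0)=v_0,
\end{equation}
and the sets $\Gamma_t=\{v(\cdot,t)=0\}$ depend only on $\partial\Omega$. They contain every smooth evolution of $\partial\Omega$, and the appearance of interior points in $\Gamma_t$ is the standard expression of non-uniqueness. We say that $\partial\Omega$ {\it fattens instantly} if $\Gamma_t$ has interior points for arbitrarily small $t>0$.

Ecker \& Huisken \cite{EH} constructed a smooth short-time flow from any closed hypersurface that is locally a Lipschitz graph. For a single entire graph, continuity suffices for the existence of a smooth flow (see Clutterbuck \cite{Cl} and Colding \& Minicozzi \cite{CM}), and uniform continuity gives uniqueness by comparison with vertical translates. In the plane, Lauer \cite{La} proved that a Jordan curve of zero area does not fatten and becomes smooth at once. These results leave the question of whether every bounded domain of class $C^0$ has a unique evolution for a short time. As far as we know this has been open for $m\ge3$, although we have not seen it stated as a formal conjecture.

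We show (Theorem \ref{main}) that the answer is negative for all $m\ge3$, so that it is positive exactly when $m=2$. More precisely, for our domain there are times $t_k\to0$ and balls $O_k$ with the following property. At time $t_k$ the ball $O_k$ lies inside the evolution of every outer approximation of $\Omega$, and outside the evolution of every inner one. This applies to the diffeomorphic $C^\infty$ approximations of \cite{BZ}, however close they are to $\Omega$ (Remark \ref{approx}).

The construction starts from an idea of \cite{BZ}. The signed distance is strictly monotone along a good direction, and this property survives averaging by a partition of unity. We can therefore stack infinitely many different planar domains into one domain of class $C^0$, provided that they share their good directions (Section \ref{good}). We then show that mean curvature flow itself averages signed distances. If two sets $A$ and $S$ alternate in very thin layers, then after a very short time the layers have merged into the set $\{d_A+d_S>0\}$ (Proposition \ref{laminate}). Nesting such laminates reduces the problem to a recursion for sets of one dimension less.

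To see why the recursion can be unstable, measure a perturbation by the translation along a good direction $e$ that is needed to undo it. For a single graph this quantity cannot increase. However, a slab of thickness $h$ perpendicular to $e$ has thickness $h/\cos\theta$ along a direction making an angle $\theta$ with $e$. By \cite[Theorem 6.1]{BZ} a continuous field of good directions on the boundary of a bounded planar domain covers the whole circle, so there are many turns to exploit. We show (Proposition \ref{polygon}) that a perturbation can be carried along each side of a polygon without loss, and enlarged by a fixed factor at each vertex. Infinitely many circuits take an arbitrarily short time, and they raise an arbitrarily small perturbation to a definite size.

\medskip
Several earlier results are related to ours. Hershkovits \cite{He} proved short-time uniqueness and smoothness for sufficiently Reifenberg flat sets, a class that neither contains nor is contained in the one studied here. Soner \cite{So} and Barles, Soner \& Souganidis \cite{BSS} excluded fattening by comparing a set with its images under symmetries of the equation. The standard examples of fattening for compact sets come from a local singularity, such as the crossing of a figure eight \cite{ES} or a cone \cite{AIC}. Chodosh, Daniels-Holgate \& Schulze \cite{CDS} showed, for $3\le m\le7$, that a hypersurface with an isolated conical singularity fattens instantly if and only if the cone does. Hershkovits \& White \cite{HW} deduced non-fattening from a local condition at each singular point. Our example shows that instant fattening is not a local property in general (Remark \ref{nonlocal}).

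Some of our tools also have precedents. The rapid disappearance of thin regions is well known, and has been exploited for non-compact data by Ilmanen \cite{Il} and by Drugan \& Nguyen \cite{DN}. Our barriers are rotated grim reapers, which also describe the edge of the ancient pancake of Bourni, Langford \& Tinaglia \cite{BLT}. Interpolating between two sets by averaging their signed distances is a standard device in image processing \cite{RU}. We have not seen it derived from mean curvature flow.

\section{Good directions and the signed distance}\label{good}

Throughout, $m\ge3$ and $n=m-1$, and points of $\R^m$ are written $X=(p,y)\in\R^n\times\R$. For a nonempty proper open subset $D$ of a Euclidean space we set
$$d_D(p)=\dist(p,D^c)-\dist(p,D).$$
This function increases with $D$. In particular
\begin{equation}\label{ballbound}
B(c,R)\subset D\quad\Longrightarrow\quad d_D(p)\ge R-|p-c|\ \mbox{ for all }p.
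\end{equation}
The first lemma is taken from the proof of \cite[Proposition 3.1]{BZ}, where a similar observation of Iwaniec and Onninen is also credited.

\begin{lemma}\label{mono}
Suppose that within a ball $O$ the set $D$ is the region below a continuous graph, the upward direction being $e$. Let $t>0$, and suppose that $O$ contains the closed balls with centres $p$ and $p+te$ and radius $\max\{|d_D(p)|,|d_D(p+te)|\}$. Then $d_D(p+te)<d_D(p)$.
\end{lemma}

\begin{proof}
If $d_D(p+te)\ge0$, the closed ball of that radius about $p+te$ lies in $\bar D$. Its translate by $-te$ is a compact subset of $D$, which gives the inequality. If $d_D(p)\le0$ we argue in the same way with the complement. In the remaining case $d_D(p+te)<0<d_D(p)$.
\end{proof}

Conversely, monotone functions produce good directions.

\begin{lemma}\label{graph}
Let $v_0$ be continuous, let $v_0(X_0)=0$, and suppose that near $X_0$ the function $v_0$ is strictly increasing in the direction $e$. Then near $X_0$ the set $\{v_0>0\}$ is the region above a continuous graph in the direction $e$, and this graph is $\{v_0=0\}$.
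\end{lemma}

\begin{proof}
For each small $t>0$ we have $v_0(X-te)<0<v_0(X+te)$ when $X=X_0$, and hence when $X$ is close to $X_0$. So every nearby segment parallel to $e$ contains exactly one zero. The same argument at the other zeros shows that the zero depends continuously on the segment.
\end{proof}

We next describe how the slices of our domain will be joined.

\begin{lemma}\label{glue}
Let $d_{-1},d_0,d_1,\dots$ be continuous on $\R^n$, with $|d_k-d_{-1}|\le H_k$ for $k\ge0$, where $H_k$ is nonincreasing and tends to $0$. Let $Y_{-1},Y_0,\dots$ be bounded open subsets of $\R$ with $\bar Y_k\subset Y_{k-1}$. Let $\chi_k:\R\to[0,1]$ be smooth, equal to $1$ on $\bar Y_k$ and supported in $Y_{k-1}$. Then
\begin{equation}\label{defg}
g(p,y)=d_{-1}(p)+\sum_{k\ge0}\chi_k(y)\big(d_k(p)-d_{k-1}(p)\big)
\end{equation}
is continuous, each $g(\cdot,y)$ is a convex combination of at most two of the $d_k$, and
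\begin{equation}\label{gclose}
|g(p,y)-d_{-1}(p)|\le H_k\quad\mbox{if }y\in Y_k,\ k\ge0.
\end{equation}
\end{lemma}

\begin{proof}
For $y\in Y_{k-1}\setminus Y_k$ we have $g=(1-\chi_k)d_{k-1}+\chi_kd_k$. For $y\notin Y_{-1}$, and for $y\in Y_\infty:=\bigcap_kY_k$, we have $g=d_{-1}$. This gives the last two assertions. Away from the compact set $Y_\infty$ the sum is locally finite, and at points of $Y_\infty$ continuity follows from \eqref{gclose}.
\end{proof}

\section{Barriers for thin plates and thin gaps}

It is convenient to treat the two sides of the moving boundary in the same way.

\begin{definition}
A {\rm flow} is a family of open sets $U_t=\{u(\cdot,t)>0\}$, $t\ge0$, where $u$ is a bounded continuous viscosity solution of $u_t=\M u$ in $\R^m\times[0,\infty)$.
\end{definition}

If $v$ solves \eqref{lse}, then $\{v>-\eps\}$ and $\{v<\eps\}$ are flows. A flow restarted at a later time is again a flow. We use only the following part of the definition of a viscosity solution \cite{ES}. If $\phi$ is smooth and $u-\phi$ has a local minimum at a positive time, then at that point $\phi_t\ge\M\phi$ when $D\phi\ne0$, and $\phi_t\ge0$ when $D\phi=0$ and $D^2\phi=0$. This gives a standard comparison principle.

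\begin{lemma}\label{barrier}
Let $Q\subset\R^m$ be compact and let $\psi$ be continuous on $Q\times[0,T]$. Suppose that near its zero set $\psi$ is smooth, with $D\psi\ne0$ and $\psi_t<\M\psi$. Put $Q_t=\{X\in Q:\psi(X,t)\ge0\}$. If a flow satisfies $Q_0\subset U_0$ and $Q_t\cap\partial Q\subset U_t$ for $0\le t\le T$, then $Q_t\subset U_t$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
By compactness there is $\eta>0$ such that the conditions on $\psi$ hold near $\{-\eta\le\psi\le0\}$, and such that $u>\eta$ at the points of the parabolic boundary where $\psi\ge-\eta$. Choose a smooth nondecreasing $\chi$, equal to $\eta$ on $[0,\infty)$ and to a constant less than $\inf u$ on $(-\infty,-\eta]$. Then $\phi=\chi(\psi)$ is smooth, and $\phi<u$ on the parabolic boundary.

Let $\sigma>0$. If $u-\phi+\sigma/(T-t)$ were negative somewhere, it would have an interior minimum. If $\chi'(\psi)>0$ there, then $\phi_t>\M\phi$, that is $\psi_t>\M\psi$, which is false. If $\chi'(\psi)=0$, then also $\chi''(\psi)=0$, and we get $-\sigma/(T-t)^2\ge0$. Letting $\sigma\to0$ we conclude that $u\ge\phi=\eta$ on $Q_t$.
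\end{proof}

Taking $\psi=\rho^2-|X-X_0|^2-2mt$ shows that every flow satisfies
\begin{equation}\label{sphere}
\bar B(X_0,\rho)\subset U_0\quad\Longrightarrow\quad\bar B(X_0,\rho/2)\subset U_t\ \mbox{ for }0\le t\le\rho^2/4m.
\end{equation}
The next two lemmas say that a plate of thickness $\pi a$ retracts with speed at most about $1/a$, and that a gap of width $\pi a$ closes with speed at least about $1/a$. The agreement of the two speeds will be essential. In the proofs we write $\M\psi={\rm tr}(\Pi D^2\psi)$, where $\Pi$ is the orthogonal projection onto $(D\psi)^\perp$.

\begin{lemma}\label{plate}
Let $0<b<\pi a/2$, $r>0$ and $c>1/a+n/r$. If a flow satisfies $\bar B(p_0,R)\times[-\pi a/2,\pi a/2]\subset U_0$, then
$$\bar B\big(p_0,\,R-r-ct+a\log\cos(b/a)\big)\times[-b,b]\subset U_t$$
for as long as this radius is positive.
\end{lemma}

\begin{proof}
Let $\varrho(p)=(|p-p_0|^2+r^2)^{1/2}$ and
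$$\psi=a\log\cos(y/a)-\varrho(p)+R-ct.$$
Take $Q=\bar B(p_0,R)\times[-b',b']$, with $b'\in(b,\pi a/2)$ so close to $\pi a/2$ that $\psi<0$ on $\partial Q$. The only critical point of $\psi$ is $(p_0,0)$, where $\psi=R-r-ct>0$. Since $|D\varrho|\le1$,
$$\Pi_{yy}=\frac{|D\varrho|^2}{|D\varrho|^2+\tan^2(y/a)}\le\cos^2(y/a).$$
Also $\psi_{yy}=-a^{-1}\cos^{-2}(y/a)$ and $0\le D^2\varrho\le I/r$. Hence $\M\psi\ge-1/a-n/r>\psi_t$. Now apply Lemma \ref{barrier} and use $\varrho\le|p-p_0|+r$.
\end{proof}

\begin{lemma}\label{gap}
Let $0<b<\pi a/2$ and $r\ge-a\log\cos(b/a)$. Let $q:[0,T]\to\R^n$ be smooth, with $|\dot q|<1/a-n/r$. Suppose that a flow satisfies
$$\bar B(q(0),2r)\times[-b,b]\subset U_0,\qquad\bar B(q(t),2r)\times\{-b,b\}\subset U_t\quad(0\le t\le T).$$
Then $\bar B(q(T),r)\times[-b,b]\subset U_T$.
\end{lemma}

\begin{proof}
Take $Q=\bar B(0,L)\times[-b,b]$ with $L$ large, and
$$\psi=r-|p-q(t)|-a\log\cos(y/a).$$
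Then $Q_t$ contains $\bar B(q(t),r)\times[-b,b]$ and is contained in $\bar B(q(t),2r)\times[-b,b]$. On the zero set we have $|p-q(t)|\ge r$ and $\Pi_{yy}=\cos^2(y/a)$. Therefore $\M\psi\ge1/a-n/r>|\dot q|\ge\psi_t$, and Lemma \ref{barrier} applies.
\end{proof}

\section{The flow of a fine laminate}

\begin{definition}
Let $K',K\subset\R^m$ be compact. We say that $K'$ {\rm leads to $K$ within time $\tau$} if there is $t\in[0,\tau]$ such that $K\subset U_t$ for every flow with $K'\subset U_0$.
\end{definition}

\begin{remark}\label{cover}\rm
This property can be checked locally. Suppose that finitely many balls $B(X_i,\rho_i/2)$ cover $K$, and put $\tau_1=\min\{\tau,\min_i\rho_i^2/4m\}$. If $K'_i$ leads to $\bar B(X_i,\rho_i)$ within time $\tau_1$ for each $i$, then \eqref{sphere} shows that $\bigcup_iK_i'$ leads to $K$ within time $\tau$.
\end{remark}

Let $Y\subset\R$ be a finite union of disjoint bounded open intervals, and let $N\ge3$ be odd. Cut each interval into $N$ equal open {\it stripes}, numbered consecutively from $1$ to $N$. Denote by $Y^o$ the union of the odd stripes and by $Y^e$ that of the even ones. Note that $\overline{Y^e}\subset Y$. For nonempty bounded open sets $A,S\subset\R^n$ we define
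$$A\star S=\{p\in\R^n:d_A(p)+d_S(p)>0\}.$$
For a further open set $C\subset\R^n$ we consider the open sets
$$W=(A\times Y^o)\cup(S\times Y^e)\cup(C\times Y),\qquad W'=W\cup\big((A\cap S)\times Y\big),$$
which depend on $N$.

\begin{proposition}\label{laminate}
Let $K\subset((A\star S)\cup C)\times Y$ be compact and let $\tau>0$. For all sufficiently large odd $N$, some compact subset of $W'$ leads to $K$ within time $\tau$.
\end{proposition}

\begin{proof}
Let $X_0=(p_0,y_0)\in K$. By Remark \ref{cover} it suffices to find $r>0$, independent of $N$, such that a compact subset of $W'$ leads to $\bar B(X_0,r)$ within a time tending to $0$ as $N\to\infty$. This is trivial if $p_0\in(A\cap S)\cup C$. Otherwise we may assume that $p_0\notin S$, since the argument below is symmetric in $A$ and $S$.

Then $d_A(p_0)>\dist(p_0,S)$. Choose $q_0\in S$ and $R$ with $0<\ell:=|q_0-p_0|<R<d_A(p_0)$. Next choose $\mu>1$ and $r>0$ such that
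$$\mu^5\ell+4r<R,\qquad\bar B(q_0,2r)\subset A\cap S,\qquad I:=[y_0-2r,y_0+2r]\subset Y.$$
Let $\pi\delta$ be the width of the stripes near $y_0$, and let $y_i$ be the midpoints of the odd stripes contained in $I$. Suppose that $U_0$ contains the following compact subsets of $W'$:
$$\bar B(q_0,2r)\times I,\qquad\bar B(p_0,R)\times\{|y-y_i|\le\pi\delta/(2\mu)\}.$$
Put $T=\mu^3\delta\ell$ and $b_1=\pi\delta/(2\mu^2)$. For small $\delta$, Lemma \ref{plate} with $a=\delta/\mu$, $b=b_1$ and $c=\mu^2/\delta$ gives
\begin{equation}\label{cores}
\bar B\big(p_0,\,R-2r-\mu^5\ell\,t/T\big)\times\{|y-y_i|\le b_1\}\subset U_t\qquad(0\le t\le T).
\end{equation}
The gap between two consecutive plates in \eqref{cores} has half-width $b_2=\pi\delta-b_1$. Since $2-\mu^{-2}<\mu^2$, we have $b_2<\pi\mu^2\delta/2$. Let $q(t)$ move from $q_0$ to $p_0$ with constant velocity in time $T$. Then
$$|q(t)-p_0|+2r=\ell(1-t/T)+2r\le R-2r-\mu^5\ell\,t/T,$$
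so \eqref{cores} supplies the two walls required in Lemma \ref{gap}. We apply that lemma in each gap, with $a=\mu^2\delta$ and $b=b_2$. Its remaining conditions hold for small $\delta$, because $|\dot q|=1/(\mu^3\delta)$ and $b_2/a$ is independent of $\delta$. Together with \eqref{cores} this gives $\bar B(p_0,r)\times[y_0-r,y_0+r]\subset U_T$. Finally $T\to0$ as $N\to\infty$.
\end{proof}

In our application the even stripes are filled only after a finer laminate has done its work, and nothing is known on the planes separating the stripes. The following lemma removes these slits. The number $N$ is now fixed.

\begin{lemma}\label{slit}
Suppose that $A$ and $S$ are convex and that $A\cap S\cap C\ne\emptyset$. For every compact $K\subset W'$ and every $\tau>0$, some compact subset of $W$ leads to $K$ within time $\tau$.
\end{lemma}

\begin{proof}
By Remark \ref{cover} we need only consider a point of $W'\setminus W$. After a translation in $y$ this is $(p_0,0)$, where $p_0\in A\cap S$ and $0$ is a common endpoint of two stripes. Choose $q_0\in A\cap S\cap C$, and let $r>0$ be so small that
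\begin{itemize}
\item the closed $5r$-neighbourhood $\Sigma$ of the segment $[q_0,p_0]$ lies in $A\cap S$;
\item $\bar B(q_0,2r)\subset C$, and $2r$ is less than the width of the two stripes.
\end{itemize}
For small $b>0$, suppose that $U_0$ contains the compact subset
$$\big(\Sigma\times\{b/2\le|y|\le2r\}\big)\cup\big(\bar B(q_0,2r)\times[-b,b]\big)$$
of $W$. Put $T=2b|p_0-q_0|$.

Let $p\in[q_0,p_0]$. We apply Lemma \ref{plate} to all plates over $\bar B(p,5r)$ of thickness $\pi\sqrt b$ that lie in $\{b/2\le|y|\le2r\}$. We take $a=\sqrt b$, $c=2/\sqrt b$, and inner half-width $(\pi\sqrt b-b)/2$. Up to time $T$ the radius is at least
$$4r-4\sqrt b\,|p_0-q_0|+\sqrt b\,\log\sin(\sqrt b/2),$$
which exceeds $2r$ for small $b$. Hence
$$\bar B(p,2r)\times\{b\le|y|\le r\}\subset U_t\qquad(p\in[q_0,p_0],\ 0\le t\le T).$$
Now apply Lemma \ref{gap} with $a=b$, and with $q(t)$ moving from $q_0$ to $p_0$ at speed $1/(2b)$. We obtain $\bar B(p_0,r)\times[-r,r]\subset U_T$. As $r$ is independent of $b$, and $T\to0$ with $b$, the proof is complete.
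\end{proof}

The two results combine into a form that can be iterated.

\begin{proposition}\label{step}
Let $A,S$ be bounded, open and convex, and let $C$ be open with $A\cap S\cap C\ne\emptyset$. Let $K\subset((A\star S)\cup C)\times Y$ be compact and let $\tau>0$. For all sufficiently large odd $N$ there exist $\tau'>0$ and compact sets
$$E\subset A\times Y^o,\qquad F\subset C\times Y,\qquad K'\subset S\times Y^e$$
with the following property. If a flow satisfies $E\cup F\subset U_0$, and $K'\subset U_s$ for some $s\in[0,\tau']$, then $K\subset U_t$ for some $t\in[0,\tau]$.
\end{proposition}

\begin{proof}
By Proposition \ref{laminate} and Lemma \ref{slit}, a compact subset of $W$ leads to $K$ within time $\tau/2$. Write this set as $E'\cup F'\cup K'$, where the three pieces are compact subsets of the three open sets that make up $W$. Let $E$ and $F$ be compact neighbourhoods of $E'$ and $F'$ in the same open sets. By \eqref{sphere} there is $\tau'\in(0,\tau/2]$ such that $E\cup F\subset U_0$ implies $E'\cup F'\subset U_s$ for all $s\le\tau'$. Now restart the flow at time $s$.
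\end{proof}

\section{Carrying a perturbation around a polygon}

There is no flow in this section, only the operation $\star$. We write $p=(p',w)\in\R^2\times\R^{m-3}$. When $m=3$ all conditions on $w$ are to be omitted. Functions of $p'$ are also regarded as functions of $p$.

Let $P\subset\R^2$ be the open regular polygon with $10^4$ sides of unit length. Its exterior angle is $\theta=2\pi/10^4<10^{-3}$. Denote its consecutive vertices by $V_j$, periodically in $j$, and let $e_j$ be the outward normal of the side $[V_j,V_{j+1}]$. Put
$$G_j=\{p':|p'-V_j|<0.7,\ |d_P(p')|<0.05\}.$$

\begin{proposition}\label{polygon}
For $k\ge0$ there exist polygons $D_k\subset\R^2$, nonincreasing numbers $H_k\in(0,10^{-4})$ tending to $0$, and bounded open convex sets $A_k^\pm,S_k^\pm\subset\{|w|<1\}\subset\R^n$ with the following properties, in which $d_k=d_{D_k}$ and
$$C_k^\pm=\{p:H_k<\pm d_P(p)<2H_k,\ |w|<1\}.$$

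{\rm(i)} $|d_k-d_P|\le H_k$. For every $j$, both $d_k$ and $d_P$ are strictly decreasing in the direction $e_j$ in $G_j$.

{\rm(ii)} $\pm d_k>0$ on $A_k^\pm$, and $\pm d_P>-H_k$ on $S_k^\pm$.

{\rm(iii)} $S_k^\pm\subset(A_k^\pm\star S_{k+1}^\pm)\cup C_k^\pm$ and $A_k^\pm\cap S_{k+1}^\pm\cap C_k^\pm\ne\emptyset$.

{\rm(iv)} $S_k^+\cap S_k^-\ne\emptyset$.
\end{proposition}

The sets $S_k^+$ and $S_k^-$ will be claimed by the outer and the inner evolution respectively, and their overlap is the perturbation. It travels in the direction of decreasing $k$.

\begin{proof}
Fix $\lambda>1$ and $\kappa>0$ with
\begin{equation}\label{gain}
\lambda(\cos\theta+2\kappa)<1.
\end{equation}
Then $\lambda<1.001$ and $\kappa<0.001$. For $j\ge0$ let $h_j=h_0\lambda^{-j}$ and $\omega_j=\sum_{i<j}h_i$, where $h_0$ is so small that $\sum_jh_j<10^{-6}$.

For each $j\ge1$ we define finitely many moves along the side $[V_j,V_{j+1}]$. While $j$ is fixed we write $h=h_j$, $\omega=\omega_j$ and $H=40h$, and we let $C^\pm$ be the sets corresponding to $H$. We use coordinates $p'=(x,z)$ in which $V_j=(0,0)$, $V_{j+1}=(1,0)$ and $e_j=(0,1)$. Thus $e_{j\pm1}=(\pm\sin\theta,\cos\theta)$. Near this side $P$ is the region below the graph of a function $f$ that vanishes on $[0,1]$ and satisfies $|f'|\le\tan\theta$. Consequently
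\begin{equation}\label{flat}
|d_P+z|\le h\qquad\mbox{if }-3h\le x\le1+3h,\ |z|\le60h.
\end{equation}

\smallskip{\it Step 1 (states).} A {\it state} on side $j$ is a triple $(\xi,a,R)$ with $0\le\xi\le1$ and $0<4a\le R\le h$. Its set $S^+$ is the union of the open balls of radius $R$ with centres
\begin{equation}\label{centres}
(\xi+a-R,\,z,\,w),\qquad-50h\le z\le h,\quad|w|\le\omega.
\end{equation}
Its set $S^-$ is the image of $S^+$ under the half-turn $(x,z)\mapsto(2\xi-x,-z)$. Both sets are convex and contain $(\xi,0,0)$. By \eqref{flat}, $\pm d_P>-3h$ on $S^\pm$. The {\it initial state} on side $j$ is $(1,\kappa h/4,\kappa h)$.

\smallskip{\it Step 2 (walls).} Let $0<\eta<h$, $\xi_0\in[-h,1]$ and $\sigma=\pm1$. Let $\varphi$ be the odd continuous function that equals $-11h$ on $[\eta,10h]$, vanishes on $[21h,\infty)$, and is affine on $[0,\eta]$ and on $[10h,21h]$. Note that $\varphi'\le1$. Let $D$ be the polygon obtained from $P$ on replacing $f(x)$ by $f(x)+\sigma\varphi(x-\xi_0)$. Define
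$$A^+=\{\eta<\sigma(\xi_0-x)<10h,\ -60h<z<10h,\ |w|<\omega+10h\},$$
and let $A^-$ be its image under the half-turn about $(\xi_0,0)$. Then $\pm d_D>0$ on $A^\pm$. The Hausdorff distance between $D$ and $P$ is at most $11h$, and the same is true of their complements. Hence $|d_D-d_P|\le22h<H$. Moreover
\begin{equation}\label{wall}
d_{A^+}(p)=\sigma(\xi_0-x)-\eta\qquad\mbox{if }|x-\xi_0|\le3h,\ -51h\le z\le2h,\ |w|\le\omega+h,
\end{equation}
since for such $p$ the nearest point of $\partial A^+$ lies on the face $\sigma(\xi_0-x)=\eta$.

\smallskip{\it Step 3 (moving along the side).} Given a state $(\xi,a,R)$ with sets $S^\pm$, put $s=\min\{\xi,R/8\}$ and define a new state, with sets $\tilde S^\pm$, by
$$\tilde\xi=\xi-s,\qquad\tilde a=a/4,\qquad\tilde R=\min\{h,5R/4\}.$$
Use the wall with $\xi_0=\xi-2s$, $\eta=a/2$ and $\sigma=1$. We claim that
\begin{equation}\label{move}
\tilde S^\pm\subset A^\pm\star S^\pm,\qquad A^\pm\cap S^\pm\cap C^\pm\ne\emptyset.
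\end{equation}
A half-turn exchanges the two signs and replaces $s$ by $-s$. So it is enough to treat the sign $+$ using only $|s|\le R/8$.

Let $c=(\xi+a-R,z_0,w_0)$ be one of the centres \eqref{centres}, and let $p$ lie in the ball of $\tilde S^+$ with the same $z_0,w_0$. By \eqref{ballbound} and \eqref{wall},
$$d_{A^+}(p)+d_{S^+}(p)\ge(\xi-2s-a/2-x)+R-|p-c|.$$
The right-hand side is positive inside a paraboloid with focus $c$. Its vertex is $(\tilde\xi+\tilde a,z_0,w_0)$, and its focal distance is $L=R-s-3a/4\ge11R/16$. The inside of the paraboloid is the set
$$|(z-z_0,w-w_0)|^2<4L(\tilde\xi+\tilde a-x).$$
It contains every open ball of radius at most $2L$ that touches the vertex from the left. Since $\tilde R\le2L$, the inclusion in \eqref{move} follows. The point $(\xi+a-R,-50h,0)$ lies in $S^+$. It lies in $A^+$ because $2s+a/2\le3R/8<R-a$, and in $C^+$ by \eqref{flat}. This proves \eqref{move}.

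Starting from the initial state, finitely many such moves bring us to a state $(0,a,h)$. The width $a$ of the overlap is now very small, but its height has not changed.

\smallskip{\it Step 4 (turning the corner).} Let $S^\pm$ belong to the state $(0,a,h)$, and use the reversed wall with $\xi_0=0$, $\eta=a/2$ and $\sigma=-1$. Suppose that
\begin{equation}\label{box}
|x|<h/2,\qquad-50h\le z\le h,\qquad|w|\le\omega.
\end{equation}
Using the centre $(a-h,z,w)$ in \eqref{ballbound} gives $d_{S^+}(p)\ge a-x$, while $d_{A^+}(p)=x-a/2$ by \eqref{wall}. So the whole box \eqref{box} lies in $A^+\star S^+$, however small $a$ is. Also $(3a/4,-50h,0)\in A^+\cap S^+\cap C^+$.

Let $\tilde S^\pm$ be the sets of the initial state on side $j-1$, which is centred at $V_j$. A point of $\tilde S^+$ has $|w|<\omega_{j-1}+\kappa h_{j-1}\le\omega$. Its planar part lies within $2\kappa\lambda h$ of a point $V_j+\zeta e_{j-1}$ with $-50\lambda h\le\zeta\le\lambda h$. Hence, by \eqref{gain},
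$$|x|\le\lambda h(50\sin\theta+2\kappa)<h/2,\qquad-51h<z\le\lambda h(\cos\theta+2\kappa)<h.$$
If $z\ge-50h$ the point is in the box \eqref{box}, and otherwise it is in $C^+$ by \eqref{flat}. The half-turn about $V_j$ gives the same conclusions for the other sign. Thus
\begin{equation}\label{turn}
\tilde S^\pm\subset(A^\pm\star S^\pm)\cup C^\pm,\qquad A^\pm\cap S^\pm\cap C^\pm\ne\emptyset.
\end{equation}
At this move the scale has grown from $h_j$ to $h_{j-1}=\lambda h_j$.

\smallskip{\it Step 5 (conclusion).} Number all the moves by $k=0,1,\dots$ in reverse order. Thus we list the corner move of side $1$, then the other moves of side $1$ from last to first, then the corner move of side $2$, and so on. Let $D_k$, $A_k^\pm$, $H_k$ be the data of move $k$. Let $S_{k+1}^\pm$ be the sets from which it starts and $S_k^\pm$ those it produces. Properties (ii)--(iv) and the estimate in (i) have been proved.

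It remains to check monotonicity. A polygon $D$ used on side $j$ is a graph in the direction $e_j$ near that side, by construction. If $\sigma=1$, its slopes are at most $1+\tan\theta<\cot\theta$. The outward normals of its edges near that side then have positive scalar product with $e_{j+1}$, so it is a graph in the direction $e_{j+1}$ as well.

Now fix a vertex $V_j$, and read the labels of sides modulo $10^4$. In $B(V_j,0.9)$ a polygon $D_k$ can differ from $P$ in only two cases. Either it belongs to side $j$, or it belongs to side $j-1$ and has $\sigma=1$, since the reversed walls of side $j-1$ are placed at $V_{j-1}$. In both cases $D_k$ is, within this ball, the region below a continuous graph in the direction $e_j$. The same is true of $P$. Lemma \ref{mono} now gives (i).
\end{proof}

\section{Instant fattening of bounded $C^0$ domains}

We can now prove the main result.

\begin{theorem}\label{main}
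Let $m\ge3$. There exist a bounded domain $\Omega\subset\R^m$ of class $C^0$, positive times $t_k\to0$ and open balls $O_k$ such that the following hold for all $k$ and all $t\in[t_k,2t_k]$.

{\rm(i)} $O_k\subset U_t$ for every flow with $\bar\Omega\subset U_0$, and also for every flow with $\R^m\setminus\Omega\subset U_0$.

{\rm(ii)} $O_k\subset\Gamma_t$, where $\Gamma_t$ is the level set flow of $\partial\Omega$.

\noindent In particular $\partial\Omega$ fattens instantly.
\end{theorem}

\begin{proof}
We use the sets given by Proposition \ref{polygon}.

\smallskip{\it Step 1 (choice of the stripes).} We choose inductively finite unions of intervals $Y_k$, closed balls $\mathcal B_k$ of radius $r_k$, compact sets $K_k^\pm$ and times $\tau_k$ such that
$$\mathcal B_k\subset K_k^\pm\subset S_k^\pm\times Y_k,\qquad0<\tau_k\le t_k:=r_k^2/8m.$$
Begin with $Y_0=(0,1)$ and any closed ball $\mathcal B_0\subset(S_0^+\cap S_0^-)\times Y_0$, and put $K_0^\pm=\mathcal B_0$ and $\tau_0=t_0$.

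Given these objects for the index $k$, apply Proposition \ref{step} for each sign to $A_k^\pm$, $S_{k+1}^\pm$, $C_k^\pm$, $Y_k$, $K_k^\pm$ and $\tau_k$. This is allowed by Proposition \ref{polygon}(iii), and we may use the same $N$ for both signs. Put $Y_{k+1}=Y_k^e$. By Proposition \ref{polygon}(iv) there is a closed ball $\mathcal B_{k+1}\subset(S_{k+1}^+\cap S_{k+1}^-)\times Y_{k+1}$. Let $K_{k+1}^\pm$ be its union with the corresponding set $K'$, and let $\tau_{k+1}$ be the least of $t_{k+1}$ and the two numbers $\tau'$. We also obtain compact sets $E_k^\pm\subset A_k^\pm\times Y_k^o$ and $F_k^\pm\subset C_k^\pm\times Y_k$. For either sign, every flow with $E_k^\pm\cup F_k^\pm\subset U_0$ satisfies
\begin{equation}\label{chain}
K_{k+1}^\pm\subset U_s\mbox{ for some }s\le\tau_{k+1}\quad\Longrightarrow\quad K_k^\pm\subset U_t\mbox{ for some }t\le\tau_k.
\end{equation}
The intervals of $Y_k$ have length at most $3^{-k}$, so $t_k\to0$.

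\smallskip{\it Step 2 (the domain).} Let $Y_{-1}=(-1,2)$ and $d_{-1}=d_P$, and choose functions $\chi_k$ as in Lemma \ref{glue}. The projections of $E_k^\pm$ on the $y$-axis are compact and disjoint from $\bar Y_{k+1}$, so we may require that $\chi_{k+1}$ vanish on them. Define $g$ by \eqref{defg}, and set
$$v_0=\max\big\{-1,\ \min\{g,\,3-|y|,\,2-|w|\}\big\},\qquad\Omega=\{v_0>0\}.$$
Since $|g-d_P|\le H_0$, the continuous function $v_0$ equals $-1$ outside a compact set, and $\Omega$ is bounded.

Let $X_0$ be a zero of $v_0$. If $g(X_0)=0$, its planar part lies in some $G_j$. There $g$ is strictly increasing in the direction $-e_j$, being for each $y$ a convex combination of functions with this property. Form the sum of those of the following vectors that apply: $-e_j$ if $g(X_0)=0$, the inward normal of $\{|y|<3\}$ if $|y|=3$, and the inward normal of $\{|w|<2\}$ if $|w|=2$. The function $g$ does not depend on $w$, nor on $y$ when $|y|>2$. Hence $v_0$ is strictly increasing near $X_0$ in the direction of this sum. By Lemma \ref{graph}, $\partial\Omega=\{v_0=0\}$ is locally a continuous graph with $\Omega$ on one side.

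The convex set $\{d_P>H_0,\ |y|<3,\ |w|<2\}$ lies in $\Omega$. Any other point of $\Omega$ is joined to it within $\Omega$ by a short segment in one of the directions $-e_j$. Thus $\Omega$ is connected, and is a domain of class $C^0$.

On $E_k^\pm$ we have $g=d_k$. So by Proposition \ref{polygon}(ii), \eqref{gclose} and the definition of $C_k^\pm$,
\begin{equation}\label{signs}
\pm v_0>0\ \mbox{ on }E_k^\pm\cup F_k^\pm,\qquad\pm v_0>-2H_k\ \mbox{ on }K_k^\pm.
\end{equation}

\smallskip{\it Step 3 (fattening).} Consider a flow as in (i). Take the sign $+$ if $\bar\Omega\subset U_0$, and the sign $-$ if $\R^m\setminus\Omega\subset U_0$. By compactness $U_0$ contains $\{\pm v_0>-\eps\}$ for some $\eps>0$. By \eqref{signs} it contains every $E_l^\pm\cup F_l^\pm$, and it contains $K_l^\pm$ as soon as $2H_l<\eps$.

Fix $k$ and choose such an $l>k$. Applying \eqref{chain} $l-k$ times shows that $\mathcal B_k\subset U_s$ for some $s\le t_k$. Let $O_k$ be the open ball concentric with $\mathcal B_k$ and of half its radius. By \eqref{sphere}, $O_k\subset U_t$ for $s\le t\le s+2t_k$. This proves (i).

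Finally let $v$ solve \eqref{lse}. Applying (i) to the flows $\{v>-\eps\}$ and $\{v<\eps\}$ gives $|v|<\eps$ on $O_k\times[t_k,2t_k]$. As $\eps>0$ is arbitrary, (ii) follows.
\end{proof}

\begin{remark}\rm
The restriction $m\ge3$ is necessary. The boundary of a bounded planar domain of class $C^0$ consists of finitely many disjoint Jordan curves of zero area. By \cite{La} its level set flow is a smooth curve shortening flow for small $t>0$.
\end{remark}

\begin{remark}\label{approx}\rm
By \cite[Theorem 5.1]{BZ} there are $C^\infty$ domains $\Omega_\eps$, diffeomorphic to $\Omega$ and converging to it as $\eps\to0$, with $\bar\Omega_\eps\subset\Omega$ and $\bar\Omega\subset\Omega_{-\eps}$ for small $\eps>0$. Part (i) applies to the flow starting from $\Omega_{-\eps}$ and to the flow starting from $\R^m\setminus\bar\Omega_\eps$. So at time $t_k$ the ball $O_k$ is inside the evolution of $\Omega_{-\eps}$ and outside that of $\Omega_\eps$, for every such $\eps$. Smoothing the domain and passing to the limit therefore does not define a unique motion.
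\end{remark}

\begin{remark}\label{nonlocal}\rm
Near each of its points, $\partial\Omega$ coincides with the entire graph of a compactly supported continuous function. Such a graph is at a positive distance from each of its vertical translates, so by comparison its level set flow never fattens. Hence instant fattening cannot be detected by examining a hypersurface near one point at a time.
\end{remark}

\begin{remark}\rm
The domain is Lipschitz at most boundary points. Each $D_k$ is a Lipschitz graph in the direction $e_j$ near $V_j$. The proof of Lemma \ref{mono} therefore gives $d_k(p+te_j)\le d_k(p)-c_kt$ in $G_j$, for small $t>0$ and some $c_k>0$. It follows that $\partial\Omega$ is Lipschitz near every point whose coordinate $y$ is outside $\bigcap_kY_k$, a Cantor set of measure zero.
\end{remark}

\begin{remark}\rm
The stripes are chosen by compactness arguments, so the proof gives no explicit modulus of continuity for $\partial\Omega$, and no bound on its area. We have not determined which moduli of continuity permit instant fattening, nor whether it can occur for a domain of class $C^0$ with finite perimeter.
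\end{remark}

\end{document}
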